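\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Steady waves on deep water]{Steady waves on 2D deep water never flatten out}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The amplitude of a steady gravity wave on a two-dimensional, infinitely deep, irrotational flow is shown to be controlled by its oscillation over any one interval of fixed length. Hence no solitary waves exist, however slowly they decay and even if they decay in one direction only. Stagnation points and overhanging profiles are allowed. Moreover, a steady wave that is nearly flat on a single interval is a periodic Stokes wave.
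\end{abstract}

\maketitle

\section{Introduction}

This note studies Babenko's equation \cite{Bab} on the real line,
\begin{equation}\label{E:deep}
\H w'=\mu(w+w\H w'+\H(ww')),
\end{equation}
and the steady waves on deep water that it describes, with no decay, integrability or periodicity assumed. The unknown $w$ is the elevation of the surface in a conformal parametrization, $\H$ is the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$, and $\mu=g/c^2$ for gravity $g$ and wave speed $c$. We show that a nontrivial wave has roughly the same amplitude everywhere, and we determine all waves whose amplitude is small somewhere.

\medskip

On water of finite depth the picture is rather complete. Supercritical solitary waves exist \cite{FrHy, AmTo}. Kozlov, Lokharu and Wheeler \cite{KLW} proved that subcritical ones do not, even if decay is required at one end only and at no particular rate. Waves of small amplitude are governed by an ordinary differential equation on a center manifold \cite{Mie}. In infinite depth an essential spectrum obstructs that reduction \cite{BaIo}, and the known non-existence theorems require either a sign condition or enough decay to make the profile square integrable. We remove both.

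\subsection*{Notation}
Let $\P=\{z=x+iy:y<0\}$. Let $\osc_I u=\sup_I u-\inf_I u$, where $I$ is omitted if it is $\R$. A \emph{steady wave} with parameter $\mu\in\R$ and \emph{profile} $w$ is a holomorphic function $Z=X+iY$ on $\P$ such that
\begin{subequations}\label{D:wave}
\begin{align}
&\text{$Y$ is bounded above and continuous on $\overline\P$, and $Y=w$ on $\R$;}\label{D:a}\\
&\text{$Y(iy)/y\to1$ as $y\to-\infty$;}\label{D:b}\\
&\text{$Z'\neq0$ in $\P$, and $|Z'(z)|^{-2}\to1-2\mu w(x)$ as $z\to x$, for each $x\in\R$.}\label{D:c}
\end{align}
\end{subequations}
The last condition is Bernoulli's law. The profile is not assumed to be differentiable or bounded below, $1-2\mu w$ may vanish, and $Z$ need not be injective. Section~\ref{S:formulation} shows that every solution $w\in L^\infty(\R)\cap H^1_{loc}(\R)$ of \eqref{E:deep} gives a steady wave, as does every solution of the free boundary problem.

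\begin{theorem}\label{T:main}
Let $w$ be the profile of a steady wave.

If $\mu>0$, then $\mu\|w\|_{L^\infty(\R)}$ is bounded by an absolute constant. Moreover, for each $\ell>0$ there is $C_\ell$, depending only on $\ell$, such that
\begin{equation}\label{E:main}
\|w\|_{L^\infty(\R)}\leq C_\ell\osc_I w\quad\text{for every interval $I$ of length $\ell/\mu$.}
\end{equation}
In particular, if $w(x)$ has a limit as $x\to\infty$ or as $x\to-\infty$, then $w\equiv0$.

If $\mu<0$ then $w\equiv0$, and if $\mu=0$ then $w$ is constant.
\end{theorem}

\begin{theorem}\label{T:stokes}
There is an absolute constant $\epsilon_0>0$ with the following property. If $w$ is the profile of a steady wave with $\mu>0$, and $\mu\osc_I w\leq\epsilon_0$ for one interval $I$ of length $1/\mu$, then $w$ is zero or a translate of a Stokes wave of small amplitude (see \eqref{D:stokes}). In particular, $w$ is periodic and, after a translation, even.
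\end{theorem}

Sun \cite{Sun} excluded solitary waves of one sign under a decay assumption, and Craig \cite{Cra} did so without a decay rate. Hur \cite{Hur} dropped the sign condition by means of a Pohozaev identity for \eqref{E:deep}. She assumed that $w\in H^1\cap C^{1+\alpha}$, together with decay like $|x|^{-1-\epsilon}$ if $\mu>0$ and with $\inf(1+\H w')>0$ if $\mu\leq0$. The strongest earlier result that we know is due to Ifrim and Tataru \cite{IT}. They replaced pointwise decay by the condition that the slope lie in $\dot B^{1/2}_{2,1}(\R)$, and they also treated angular crests. The first step of their proof shows that this condition forces $w\in H^1(\R)$.

These results leave open tails such as $|x|^{-\gamma}\cos\mu x$ with $0<\gamma\leq1/2$, which are natural candidates because $\cos\mu x$ solves the linearized equation. They also leave open waves that are flat at one end and oscillate at the other. Theorem~\ref{T:main} excludes both. Theorem~\ref{T:stokes} further excludes a localized disturbance that is followed by small ripples. Since $\osc_Iw\leq2\|w\|_\infty$, the estimate \eqref{E:main} is optimal up to the constant. Smallness cannot be dropped from Theorem~\ref{T:stokes}, because other periodic waves branch off the Stokes family at large amplitude \cite{BDTb}. For $\mu<0$, the periodic case of Theorem~\ref{T:main} is due to Toland \cite{Tol}.

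\medskip

The proof rests on the harmonic extension $\Phi$ of $w^2$. This is the deep water counterpart of the flow force flux function of \cite{KLW}, and the idea of exploiting its positivity comes from that paper. There, positivity is played against exponential asymptotics, which are unavailable here. We observe instead that $\nabla\Phi$ is quadratic in $Z'-1$, whereas $|Z'-1|^2\leq\Phi/y^2$ by the Cauchy--Schwarz inequality. Thus $\nabla\log\Phi=O(y^{-2})$, which is integrable in the depth. It follows that local averages of $w^2$ are all comparable to the single number $\lim_{y\to-\infty}\Phi$. This is carried out in Section~\ref{S:non}, and it already rules out solitary waves.

In Section~\ref{S:small} we compare a small wave near each point with a Stokes wave. The error is controlled by the low frequencies, where the symbol $|\xi|$ is not smooth. The identity for $\nabla\Phi$ controls these in turn, with a small factor. Hence the error vanishes. A compactness argument then completes both proofs; it does not give values for $C_\ell$ and $\epsilon_0$.

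\medskip

The method is two-dimensional. In three dimensions, Lokharu and Nilsson \cite{LN} recently excluded fully localized waves of finite energy under suitable regularity assumptions. We make no claim about slowly decaying waves in that setting.

\section{Formulation}\label{S:formulation}

We check that \eqref{D:wave} covers the free boundary problem as well as \eqref{E:deep}.

\subsection{The free boundary problem}
Let $\Gamma$ be a simple continuous curve in the $(X,Y)$-plane, both of whose ends tend to infinity. Let the fluid occupy a component $\Omega$ of the complement of $\Gamma$ on which $Y$ is bounded above. Given $g\neq0$, the stream function $\psi$ is required to satisfy, for some constants $B$ and $C$,
\begin{subequations}\label{E:stream}
\begin{align}
&\text{$\psi\in C(\overline\Omega)$ is harmonic in $\Omega$ and $\psi=0$ on $\Gamma$;}\label{E:s1}\\
&\text{$-C(1+|Y|)\leq\psi<0$ in $\Omega$;}\label{E:s2}\\
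&\text{$|\nabla\psi|^2+2gY\to B$ at each point of $\Gamma$.}\label{E:s3}
\end{align}
\end{subequations}
For $g\neq0$, the solitary wave problem in \cite[Section~2.1]{Hur} is a special case. The growth condition in \eqref{E:s2} excludes flows, such as Stokes' corner flow, whose speed becomes infinite at great depth. In these terms Theorem~\ref{T:main} has the following consequence.

\begin{corollary}\label{C:physical}
Let \eqref{E:stream} hold. Suppose that, for some $\kappa>0$, the curve $\Gamma$ contains arcs of diameter at least $\kappa$ on which the oscillation of $Y$ is arbitrarily small. (This is so if $Y$ has a finite limit along one end of $\Gamma$.) Then $\Gamma$ is a horizontal line and the flow is uniform.
\end{corollary}

\subsection{Harmonic functions in the half plane}\label{SS:prelim}
The facts collected here are classical; see \cite[Chapters I and II]{Gar} and \cite[Chapter~2]{Ran}.

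For real $u\in L^1(dx/(1+x^2))$ let
\[
\Po u(z)=\frac1\pi\int_\R\frac{|y|\,u(t)}{(x-t)^2+y^2}\,dt,\qquad \E u=\partial_y\Po u+i\,\partial_x\Po u .
\]
Then $\E u$ is the derivative of a holomorphic function with imaginary part $\Po u$. The gradient of the Poisson kernel has length equal to the kernel divided by $|y|$, so
\begin{equation}\label{E:grad}
|\E u|\leq\Po|u|/|y|.
\end{equation}
By dominated convergence, the right side tends to $0$ as $z\to\infty$ in the sector $\Sigma=\{z\in\P:|x|\leq|y|\}$. Applying \eqref{E:grad} to $u-u(x)$ shows that
\begin{equation}\label{E:holder}
|\E u|\leq CL|y|^{-1/2}\quad\text{if $|u(s)-u(t)|\leq L|s-t|^{1/2}$ for all $s,t$.}
\end{equation}

If $u\in H^1(\R)$, then $\E u(\cdot+iy)\to\H u'+iu'$ in $L^2(\R)$ as $y\to0$. A function $u\in L^\infty\cap H^1_{loc}$ is the sum of a function in $H^1(\R)$ and a bounded function that vanishes near any given compact interval. By reflection, $\E u(\cdot+iy)$ therefore converges in $L^2_{loc}$. We continue to write the limit as $\H u'+iu'$. This gives \eqref{E:deep} its meaning for $w\in L^\infty\cap H^1_{loc}$.

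\medskip

\emph{Herglotz's theorem} states that a harmonic function $h\geq0$ on $\P$ is the sum of $\alpha|y|$ and the Poisson integral of a measure $\nu\geq0$, where $\alpha=\lim_{y\to-\infty}h(iy)/|y|$ and $\int d\nu/(1+t^2)<\infty$. Consequently
\begin{equation}\label{E:growth}
h(z)\leq C_h|z-i|^2/|y|.
\end{equation}
One has $d\nu=h\,dx$ on any open interval up to which $h$ is continuous. If $h_n\to h$ pointwise, then $\nu_n\to\nu$ against continuous functions of compact support.

We use the \emph{Phragm\'en--Lindel\"of principle} in the following form. Suppose that $v$ is subharmonic in a sector of opening $\pi/4$, is continuous on its closure, and satisfies $v\leq C(1+|z|^2)$. Then $v$ does not exceed its supremum over the boundary.

\emph{Liouville's theorem} states that a subharmonic function $v$ on $\C$ which is bounded above is constant. By the mean value inequality on unit discs, it suffices that
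\begin{equation}\label{E:liouville}
v\leq C+C\log^+(1/|y|).
\end{equation}

Finally, the boundary values of $\mathbf H^\infty$, the algebra of bounded holomorphic functions on $\P$, are exactly the bounded functions whose Fourier transform is supported in $(-\infty,0]$.

\subsection{Reduction to the half plane}

\begin{lemma}\label{L:physical}
If \eqref{E:stream} holds then, after a vertical translation, there is a steady wave $Z$ which extends to a homeomorphism from $\overline\P$ onto $\overline\Omega$. Moreover $\psi\circ Z=cy$ and $\mu=g/c^2$ for some $c>0$.
\end{lemma}

\begin{proof}
By the theorems of Riemann and Carath\'eodory, there is a conformal map $Z$ from $\P$ onto $\Omega$ which extends to a homeomorphism of the closures and fixes $\infty$. It satisfies \eqref{D:a}. Herglotz's theorem gives $\psi\circ Z=cy$ with $c>0$. It also shows that $Y(iy)/y$ has a limit $\alpha\geq0$, and \eqref{E:s2} forces $\alpha>0$. We dilate $z$, changing $c$ accordingly, to obtain $\alpha=1$. We then translate vertically so that $B=c^2$. Since $|\nabla\psi|\circ Z=c/|Z'|$, condition \eqref{E:s3} becomes \eqref{D:c}.
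\end{proof}

The next proof is a local version of the Riemann--Hilbert argument in \cite{BDTa} and \cite{Hur}.

\begin{lemma}\label{L:babenko}
If $w\in L^\infty(\R)\cap H^1_{loc}(\R)$ satisfies \eqref{E:deep}, then it is the profile of a steady wave.
\end{lemma}

\begin{proof}
Let $Z$ be holomorphic with $\Im Z=y+\Po w$. Then \eqref{D:a} and \eqref{D:b} hold, and $Z'=1+\E w$. Let $J=1+\E(\mu w^2-w)$. Equation \eqref{E:deep} says precisely that the $L^2_{loc}$ boundary values satisfy $J=(1-2\mu w)\overline{Z'}$. Hence $JZ'$ converges in $L^1_{loc}$ to a real function as $y\to0$, and it extends by reflection to an entire function. By \eqref{E:grad},
\[
|JZ'-1|\leq C(|y|^{-1}+|y|^{-2}).
\]
Thus $\log^+|JZ'|$ satisfies \eqref{E:liouville}, and so $JZ'\equiv1$. It follows that $Z'\neq0$ in $\P$, and that $|J|^2=1-2\mu w$ almost everywhere on $\R$.

Since $\big|\log|J|\big|\leq|J|+|Z'|$, the harmonic function $\log|J|$ converges to $u=\frac12\log(1-2\mu w)$ in $L^1_{loc}$ as $y\to0$. For a bounded open interval $I$, the function $\log|J|-\Po(u1_I)$ therefore extends across $I$ by odd reflection. As $u:\R\to[-\infty,\infty)$ is continuous, \eqref{D:c} follows.
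\end{proof}

\section{Non-existence}\label{S:non}

Let $Z$ be a steady wave. For $\lambda>0$, the function $\lambda^{-1}Z(\lambda z)$ is a steady wave with parameter $\lambda\mu$, so we assume that $\mu\in\{-1,0,1\}$. By Herglotz's theorem, \eqref{D:a} and \eqref{D:b},
\[
Y=y+V,\qquad V:=\Po w,\qquad Z'=1+\E w.
\]
Hence, by \eqref{E:grad} and \eqref{E:growth},
\begin{equation}\label{E:crude}
|Z'(z)|\leq C|z-i|^2/y^2,\qquad Z'(z)\to1\ \text{ as $z\to\infty$ in $\Sigma$.}
\end{equation}
Here and in the next two lemmas, constants may depend on the wave.

We first bound the speed $1/|Z'|$. Part (a) below is a form of the classical fact that the pressure is positive in the fluid.

\begin{lemma}\label{L:speed}
{\rm(a)} $|Z'|^{-2}\leq1-2\mu V$ in $\P$.

{\rm(b)} If $w$ is bounded and $1-2\mu w\geq m>0$ on $\R$, then $|Z'|^{-2}\geq m$ in $\P$.
\end{lemma}

\begin{proof}
(a) Note that $1-2\mu V\geq0$, because $1-2\mu w\geq0$ by \eqref{D:c}. Let $u=-\log|Z'|$, fix $\eta>0$, and let
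\[
v=\big(u-\tfrac12\log(1-2\mu V+\eta)\big)^+ .
\]
This function is subharmonic, and by \eqref{D:c} it vanishes near each point of $\R$. Extended by zero, it is continuous and subharmonic on $\C$. In $\P$ we have $v\leq u^++C_\eta$.

For $0<t\leq1$ and a fixed $C\geq1$, the harmonic function
\[
u_t=u+2\log|z-i|+\log(C/t^2)
\]
majorizes $u^+$ on $\{y\leq-t\}$, by \eqref{E:crude}. Herglotz's theorem in that half plane gives
\[
\int_\R\frac{u^+(x-it)}{1+x^2}\,dx\leq Cu_t(-2i)\leq C\log(2/t),
\]
which is integrable in $t$. For $y\leq-1$, applying \eqref{E:growth} to $u_{1/2}$ gives $u^+\leq C|z-i|^2$. The mean value inequality on unit discs now yields $v\leq C(1+|z|^2)$ on $\C$.

By \eqref{E:crude}, $v$ is bounded on $\Sigma$. By the Phragm\'en--Lindel\"of principle, it is bounded on the two sectors that form $\P\setminus\Sigma$. Liouville's theorem gives $v\equiv0$, and we let $\eta\to0$.

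(b) For $0<m'<m$, the function $\log^+(m'|Z'|^2)$ vanishes near $\R$. Its extension by zero is subharmonic, and it satisfies \eqref{E:liouville} because $|Z'|\leq1+\|w\|_\infty/|y|$. Hence it is zero.
\end{proof}

\begin{lemma}\label{L:identity}
The function $q=\mu w^2-w$ belongs to $L^1(dx/(1+x^2))$, and
\begin{equation}\label{E:identity}
\frac1{Z'}=1+\E q,\qquad \E(\mu w^2)=\frac{(Z'-1)^2}{Z'}\qquad\text{in $\P$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be a primitive of $1/Z'$. By Lemma~\ref{L:speed}(a), $G'$ is bounded on bounded sets, so $G$ extends to a locally Lipschitz function on $\overline\P$. Let $O=\{x:1-2\mu w(x)>0\}$. By \eqref{D:c}, $Z'$ is bounded near each point of $O$, so $Z$ is Lipschitz there. By Fatou's theorem and dominated convergence, the derivatives along $\R$ of $G$ and, on $O$, of $Z$ are almost everywhere the vertical limits of $G'$ and $Z'$. Hence
\[
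(\Im G)'=-\frac{\Im Z'}{|Z'|^2}=-(1-2\mu w)w'=q'\quad\text{almost everywhere on $O$.}
\]
In particular $q'$ is bounded on bounded subsets of $O$. Since $q$ is continuous on $\R$ and constant on $\R\setminus O$, it is locally Lipschitz, and $q'=0$ almost everywhere on $\R\setminus O$. On that set $G'$ has limit $0$, by \eqref{D:c}. After adding a constant to $G$, we therefore have $\Im G=q$ on $\R$.

The function $q$ is bounded below. This is clear if $\mu=1$. If $\mu=0$ it follows from \eqref{D:a}. If $\mu=-1$ then $w$ is bounded, by \eqref{D:a} and \eqref{D:c}. Also, $G'$ is bounded on $\Sigma$. Hence, for large $C$,
\begin{equation}\label{E:lower}
\Im G+C(1+|y|)\geq0
\end{equation}
on $\R\cup\Sigma$. Lemma~\ref{L:speed}(a) and \eqref{E:growth} give $|G'|\leq C|z-i||y|^{-1/2}$, whence $|G|\leq C|z-i|^2$. By the Phragm\'en--Lindel\"of principle, \eqref{E:lower} holds throughout $\P$.

Herglotz's theorem now shows that $q\in L^1(dx/(1+x^2))$ and $\Im G=\alpha y+\Po q$ for some $\alpha\in\R$. Thus $1/Z'=\alpha+\E q$, and \eqref{E:crude} gives $\alpha=1$. Adding $Z'=1+\E w$ yields the second identity.
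\end{proof}

If $\mu=0$, then \eqref{E:identity} gives $Z'\equiv1$, which proves Theorem~\ref{T:main} in that case. From now on $\mu=\pm1$, and we set
\[
\Phi=\Po(w^2).
\]
The following estimate is the heart of the paper.

\begin{proposition}\label{P:harnack}
If $w\not\equiv0$, then there is $S\in(0,\infty)$ such that
\begin{equation}\label{E:harnack}
\Big|\log\frac{\Phi(x+iy)}S\Big|\leq\frac b{|y|}\quad\text{for all $x\in\R$ and $y\leq-b$,}
\end{equation}
where $b=(1+2\sqrt{eS})^{1/2}$.
\end{proposition}

\begin{proof}
We have $\Phi>0$. By \eqref{E:grad} and the Cauchy--Schwarz inequality, $|Z'-1|^2\leq\Phi/y^2$ and $|V|\leq\sqrt\Phi$. Hence \eqref{E:identity} and Lemma~\ref{L:speed}(a) give
\begin{equation}\label{E:key}
|\nabla\log\Phi|\leq\frac1{|Z'|\,y^2}\leq\frac{(1+2\sqrt\Phi)^{1/2}}{y^2}.
\end{equation}
By the first inequality and \eqref{E:crude}, $\log\Phi$ has a finite limit $\log S$ as $z\to\infty$ in $\Sigma$. In particular it has this limit along every vertical line.

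Fix $x$, and let $t_0$ be the infimum of those $t>0$ for which $\Phi(x+iy)\leq eS$ whenever $y\leq-t$. Integrating \eqref{E:key} from $-\infty$ gives the inequality in \eqref{E:harnack} for $y<-t_0$. If $t_0>b$, it follows that $\Phi(x-it_0)<eS$, contrary to the choice of $t_0$. Hence $t_0\leq b$.
\end{proof}

This already excludes solitary waves. Indeed, if $w$ is bounded and $w(x)\to0$ as $x\to\infty$, then $\Phi(x-ib)\to0$ by dominated convergence. For $w\not\equiv0$ this contradicts $\Phi(x-ib)\geq S/e$.

The next lemma settles the case $\mu<0$ of Theorem~\ref{T:main}.

\begin{lemma}\label{L:negative}
If $\mu=-1$, then $w\equiv0$.
\end{lemma}

\begin{proof}
Recall that $w$ is bounded. Fix $x_1\in\R$ and $\eta\in(0,1)$. The harmonic function $V-\eta\log|z-x_1-i|$ tends to $-\infty$ at infinity, so it attains its maximum over $\overline\P$ at some $x_0\in\R$. It follows that $w(x_0)\geq w(x_1)$ and $V(x_0+iy)\leq w(x_0)+\eta|y|$. The latter means that
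\[
Y(x_0)-Y(x_0+iy)\geq(1-\eta)|y|,
\]
so $\limsup_{y\to0}|Z'(x_0+iy)|\geq1-\eta$. By \eqref{D:c}, $1+2w(x_1)\leq1+2w(x_0)\leq(1-\eta)^{-2}$. Letting $\eta\to0$, we find that $w\leq0$ on $\R$.

Now $|Z'|^{-2}\leq1+2V\leq1$ by Lemma~\ref{L:speed}(a), so $V(iy)\to0$ as $y\to-\infty$. Since $w\leq0$, we have $\Phi\leq\|w\|_\infty|V|$, and hence $\Phi(iy)\to0$. Proposition~\ref{P:harnack} then forces $w\equiv0$.
\end{proof}

In the rest of the paper $\mu=1$, and $C$ denotes absolute constants. We put $S=0$ if $w\equiv0$.

\begin{lemma}\label{L:uniform}
Every steady wave with $\mu=1$ satisfies
\begin{gather}
|w|\leq C,\qquad |Z'|^{-1}\leq C,\qquad |w(s)-w(t)|\leq C|s-t|^{1/2},\label{E:uniform}\\
\|w\|_\infty^4\leq C\,\Phi(x-i)\quad\text{for every $x\in\R$.}\label{E:spread}
\end{gather}
\end{lemma}

\begin{proof}
Assume that $w\not\equiv0$. Let $Q=\Po\big((\frac12-w)^2\big)=\Po q+\frac14$, which is continuous on $\overline\P$. We have $1-2V\leq2\sqrt Q$ by the Cauchy--Schwarz inequality. Hence \eqref{E:identity} and Lemma~\ref{L:speed}(a) give
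\begin{equation}\label{E:Q}
|\nabla Q|=|1/Z'-1|\leq1+\sqrt2\,Q^{1/4}.
\end{equation}
Thus $R=(1+Q)^{3/4}$ satisfies $|\nabla R|\leq2$. Minkowski's inequality gives $|\sqrt Q-\sqrt\Phi|\leq\frac12$. By \eqref{E:harnack}, we obtain for every $x\in\R$
\begin{gather*}
C^{-1}(1+S)^{3/4}\leq R(x-ib)\leq C(1+S)^{3/4},\\
|R(x)-R(x-ib)|\leq2b\leq C(1+S)^{1/4}.
\end{gather*}
Therefore $|w|\leq C(1+S)^{1/2}$. Moreover, if $S$ exceeded a certain absolute constant, we would have $1-2w=2\sqrt Q\geq4$ everywhere on $\R$. Lemma~\ref{L:speed}(b) would then give $|Z'|\leq\frac12$, contradicting \eqref{E:crude}. So $S\leq C$ and $|w|\leq C$, and Lemma~\ref{L:speed}(a) gives $|Z'|^{-1}\leq C$. By \eqref{E:Q}, $|\nabla Q|\leq C$. As $\frac12-w=\sqrt Q$ on $\R$, this completes the proof of \eqref{E:uniform}.

Now \eqref{E:key} reads $|\nabla\log\Phi|\leq C/y^2$, so $C^{-1}S\leq\Phi(x-i)\leq CS$ for all $x$. By \eqref{E:uniform}, $|w|\geq|w(t)|/2$ on an interval of length $w(t)^2/C\leq1$ about any point $t$. Hence $w(t)^4\leq C\Phi(t-i)\leq CS$, and \eqref{E:spread} follows.
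\end{proof}

\section{Waves of small amplitude}\label{S:small}

\subsection{Stokes waves}
Write $\Lambda=\H\,d/dx$, which has symbol $|\xi|$. For $\mu=1$, equation \eqref{E:deep} is
\begin{equation}\label{E:deep1}
\Lambda w=w+w\Lambda w+\tfrac12\Lambda(w^2).
\end{equation}
We recall the classical family of its small periodic solutions; see \cite{BDTa}. It results from the Crandall--Rabinowitz theorem \cite{CR}, applied at $(k,U)=(1,0)$ to the map
\[
(k,U)\mapsto k\Lambda U-U-kU\Lambda U-\tfrac k2\Lambda(U^2)
\]
from even $2\pi$-periodic $H^2$ functions to even $2\pi$-periodic $H^1$ functions. There are smooth maps $a\mapsto k(a)\in\R$ and $a\mapsto U_a\in H^2$, defined for small $|a|$, with
\[
k(0)=1,\qquad U_a(s)=a\cos s+O(a^2),\qquad\frac1\pi\int_{-\pi}^{\pi}U_a(s)\cos s\,ds=a,
\]
such that the \emph{Stokes wave}
\begin{equation}\label{D:stokes}
W_A(x)=U_a(k(a)x+\theta),\qquad A=ae^{i\theta},\quad a\geq0,
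\end{equation}
solves \eqref{E:deep1}. For general $\mu>0$ the corresponding wave is $\mu^{-1}W_A(\mu x)$.

Let $T(a)$ and $K(a)$ be the mean values of $W_A^2$ and $W_A\Lambda W_A$. Then $T'(a)=a+O(a^2)$ and $K'(a)=O(a)$. Hence
\begin{equation}\label{E:KT}
|K(a)-K(\tilde a)|\leq C|T(a)-T(\tilde a)|\quad\text{for small $a,\tilde a\geq0$.}
\end{equation}

\begin{proposition}\label{P:small}
There is $\epsilon_1>0$ such that, if $w$ is the profile of a steady wave with $\mu=1$ and $\|w\|_\infty\leq\epsilon_1$, then $w=W_A$ for some $A$ with $|A|\leq C\|w\|_\infty$.
\end{proposition}

In the proof we write $\epsilon=\|w\|_\infty^{1/2}$, and we assume that $\epsilon$ is smaller than a suitable absolute constant.

\begin{lemma}\label{L:regular}
$Z'$ extends continuously to $\overline\P$, and $|Z'-1|\leq C\epsilon$. In particular $|w'|+|\Lambda w|\leq C\epsilon$. Moreover, \eqref{E:deep1} holds.
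\end{lemma}

\begin{proof}
By Lemma~\ref{L:speed}, $\frac12\leq|Z'|\leq2$. So $w$ is $2$-Lipschitz, and $\log|Z'|=\Po\tau$ with $\tau=-\frac12\log(1-2w)$. We have
\[
|\tau(s)-\tau(t)|\leq C\min(\epsilon^2,|s-t|)\leq C\epsilon|s-t|^{1/2}.
\]
By \eqref{E:holder}, $|Z''|=|Z'||\E\tau|\leq C\epsilon|y|^{-1/2}$. Also $|Z'-1|\leq\epsilon^2$ for $y\leq-1$, by \eqref{E:grad}. Integrating in $y$ proves the first assertion, with uniform convergence as $y\to0$. On $\R$, condition \eqref{D:c} says that $1/Z'=(1-2w)\overline{Z'}$. The real part of the first identity in \eqref{E:identity} is then \eqref{E:deep1}.
\end{proof}

\subsection{Local approximation}
Fix smooth functions $\chi_0,\chi_1,\beta:\R\to[0,1]$, with $\chi_0$ and $\chi_1$ even, such that
\begin{itemize}
\item $\chi_0=1$ near $0$, and $\chi_0$ is supported in $[-\frac14,\frac14]$;
\item $\chi_1=1$ on $[-\frac13,\frac13]$, and $\chi_1$ is supported in $[-\frac12,\frac12]$;
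\item $\beta=1$ on $[\frac78,\frac98]$, and $\beta$ is supported in $[\frac34,\frac54]$.
\end{itemize}
Let $\Pi_0$, $\Pi_1$, $\A$, $\Lambda_0$ and $\Lambda_1$ be the Fourier multipliers with symbols $\chi_0$, $\chi_1$, $2\beta$, $|\xi|\chi_0$ and $|\xi|(1-\chi_0)$. Thus $\Lambda_0=\Pi_0\Lambda$ and $\Lambda=\Lambda_0+\Lambda_1$.

A compactly supported Lipschitz symbol lies in $H^1(\R)$, so it has an integrable kernel. We apply this to $|\xi|\chi_1$, whose kernel has mean zero, and to $\chi_1/(1-|\xi|)$. For bounded real $u$ we obtain
\begin{equation}\label{E:low}
\|\Lambda_0u\|_\infty\leq C\osc\Pi_0u,\qquad \osc\Pi_0u\leq C\osc(\Pi_0u-\Lambda_0u).
\end{equation}

We measure the low frequencies of the wave by
\[
\delta=\osc\Pi_0w+\osc\Pi_0(w^2)\leq C\epsilon .
\]
With $N(u)=u\Lambda_1u+\frac12\Lambda_1(u^2)$, equation \eqref{E:deep1} becomes
\begin{equation}\label{E:split}
(\Lambda_1-1)w=N(w)+r,\qquad r=(w-1)\Lambda_0w+\tfrac12\Lambda_0(w^2).
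\end{equation}
By \eqref{E:low} and Lemma~\ref{L:regular}, $\|r\|_\infty\leq C\delta$ and $\|\Lambda_1w\|_\infty\leq C\epsilon$.

If a function has period $2\pi/k$ with $k\in[\frac78,\frac98]$, then $\Pi_0$ and $\Pi_1$ return its mean value and $\Lambda_0$ annihilates it. Hence small Stokes waves satisfy
\begin{equation}\label{E:splitW}
(\Lambda_1-1)W_A=N(W_A),\qquad \A W_A(x)=Ae^{ik(|A|)x}.
\end{equation}

Let $A(x)=\A w(x)$, so that $|A|\leq C\|w\|_\infty$. For $x_0\in\R$ let
\[
W(x)=W_{A(x_0)}(x-x_0),\qquad d=w-W.
\]
With $\langle x\rangle=(1+x^2)^{1/2}$, let
\[
\|u\|_0=\|\langle\cdot-x_0\rangle^{-3}u\|_{L^2(\R)},\qquad\|u\|_1=\|u\|_0+\|u'\|_0 .
\]
The functions $W$ and $d$ and these two norms depend on $x_0$, but the constants below do not. If a smooth symbol $m$ is bounded along with its derivatives, then multiplication by $m$ is bounded on $H^{-3}(\R)$. The multiplier $m(D)$ is therefore bounded in $\|\cdot\|_0$. In particular $\|\Lambda_1u\|_0\leq C\|u\|_1$. If $m$ also has compact support, then its kernel is a Schwartz function, and
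\begin{equation}\label{E:point}
|m(D)u(x_0)|\leq C\|u\|_0 .
\end{equation}

\begin{lemma}\label{L:approx}
For every $x_0\in\R$ we have $\|d\|_1\leq C\delta$.
\end{lemma}

\begin{proof}
Let $\rho=\sup_{x_0}\|d\|_1$. It is finite because $w$, $w'$, $W$ and $W'$ are bounded by $C\epsilon$. Let $\sigma=\epsilon\rho+\delta$. By \eqref{E:split} and \eqref{E:splitW},
\[
h:=(\Lambda_1-1)d=d\,\Lambda_1w+W\Lambda_1d+\tfrac12\Lambda_1((w+W)d)+r,
\]
and so $\|h\|_0\leq C\sigma$.

We first treat the frequencies away from $\pm1$. Since $d$ is real, $d-\Re\A d=n(D)h$, where
\[
n(\xi)=\frac{1-\beta(\xi)-\beta(-\xi)}{|\xi|(1-\chi_0(\xi))-1}.
\]
The denominator vanishes only at $\pm1$, and the numerator vanishes near these points. Thus $n$ and $\xi n$ are smooth and bounded along with their derivatives. Hence
\begin{equation}\label{E:nonres}
\|d-\Re\A d\|_1\leq C\sigma .
\end{equation}

On the support of $\beta$ the symbol of $\Lambda_1$ equals $\xi$. Therefore
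\begin{equation}\label{E:ode}
(\A d)'=i\A d+i\A h.
\end{equation}
By \eqref{E:splitW}, $\A d(x)=A(x)-A(x_0)e^{ik_0(x-x_0)}$, where $k_0=k(|A(x_0)|)$. This vanishes at $x_0$. We evaluate \eqref{E:ode} there and use \eqref{E:point}. As $x_0$ is arbitrary, we obtain
\[
\big|A'-ik(|A|)A\big|\leq C\sigma\quad\text{everywhere on $\R$.}
\]
Since $k$ is real, $|A|$ is Lipschitz with constant $C\sigma$.

Fix $x_0$ again. Then $|k(|A(x)|)-k_0|\leq C\sigma|x-x_0|$, so the derivative of $A(x)e^{-ik_0(x-x_0)}$ is bounded by $C\sigma\langle x-x_0\rangle$. Integration gives $|\A d(x)|\leq C\sigma\langle x-x_0\rangle^2$. Thus $\|\A d\|_0\leq C\sigma$, and \eqref{E:ode} gives $\|\A d\|_1\leq C\sigma$. Together with \eqref{E:nonres}, this shows that $\rho\leq C(\epsilon\rho+\delta)$. For small $\epsilon$ the first term is absorbed.
\end{proof}

\subsection{The low frequencies}

\begin{lemma}\label{L:low}
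We have $\delta\leq C\epsilon\delta$.
\end{lemma}

\begin{proof}
Since $\Pi_1W=\Pi_0W$, Lemma~\ref{L:approx} and \eqref{E:point} give $|(\Pi_1w-\Pi_0w)(x_0)|\leq C\delta$ for every $x_0$. Hence $\osc\Pi_1w\leq C\delta$. By Bernstein's inequality, $\Pi_1w$ differs from a constant by at most $C\delta$ in $C^2(\R)$. We set
\[
f=Z'-1=\E w,\qquad f_0=\E(\Pi_1w)=\Pi_1f,
\]
where multipliers act along horizontal lines. By \eqref{E:grad} and the standard bound $|\E u|\leq C\|u\|_{C^2}$,
\begin{equation}\label{E:f0}
|f_0(x+iy)|\leq C\delta/(1+|y|).
\end{equation}

Both $f$ and $f_0$ belong to $\mathbf H^\infty$, with norm at most $C\epsilon\leq\frac12$. The Fourier transform of the boundary value of $f-f_0$ is supported in $(-\infty,-\frac13]$. In other words, $f-f_0\in e^{-iz/3}\mathbf H^\infty$. The same is then true of
\[
\frac{f^2}{1+f}-\frac{f_0^2}{1+f_0}=(f-f_0)\Big(1-\frac1{(1+f)(1+f_0)}\Big),
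\]
and so $\Pi_0$ annihilates this function on every horizontal line. By \eqref{E:identity} and \eqref{E:f0},
\[
|\partial_y\Pi_0\Phi|\leq\Big|\Pi_0\frac{f^2}{1+f}\Big|=\Big|\Pi_0\frac{f_0^2}{1+f_0}\Big|\leq\frac{C\delta^2}{(1+|y|)^2}.
\]
By Proposition~\ref{P:harnack}, $\Phi\to S$ uniformly as $y\to-\infty$. Integrating in $y$, we find that
\begin{equation}\label{E:square}
\|\Pi_0(w^2)-S\|_\infty\leq C\delta^2\leq C\epsilon\delta .
\end{equation}

It remains to estimate $\osc\Pi_0w$. The functions
\[
w^2-W^2=(w+W)d,\qquad w\Lambda w-W\Lambda W=w\Lambda_0w+d\,\Lambda_1w+W\Lambda_1d
\]
have $\|\cdot\|_0$-norm at most $C\epsilon\delta$, by Lemma~\ref{L:approx} and \eqref{E:low}. Hence \eqref{E:point} gives, for every $x_0$,
\[
\big|\Pi_0(w^2)(x_0)-T(|A(x_0)|)\big|+\big|\Pi_0(w\Lambda w)(x_0)-K(|A(x_0)|)\big|\leq C\epsilon\delta .
\]
By \eqref{E:square}, it follows that $\osc T(|A|)\leq C\epsilon\delta$. By \eqref{E:KT}, $\osc K(|A|)\leq C\epsilon\delta$, and therefore $\osc\Pi_0(w\Lambda w)\leq C\epsilon\delta$.

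Applying $\Pi_0$ to \eqref{E:deep1} gives
\[
\Pi_0w-\Lambda_0w=-\Pi_0(w\Lambda w)-\tfrac12\Lambda_0(w^2).
\]
The last term is bounded by $C\epsilon\delta$, by \eqref{E:square} and the first inequality in \eqref{E:low}. The second inequality in \eqref{E:low} now gives $\osc\Pi_0w\leq C\epsilon\delta$. Together with \eqref{E:square}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:small}]
For small $\epsilon$, Lemma~\ref{L:low} gives $\delta=0$. Lemma~\ref{L:approx} with $x_0=0$ then gives $w=W_{A(0)}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The cases $\mu\leq0$ and the absolute bound were proved in Section~\ref{S:non}. It remains to prove \eqref{E:main} for $\mu=1$. Suppose that it fails for some $\ell$. After translations, there are steady waves $Z_n$ whose profiles satisfy
\begin{equation}\label{E:contra}
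\osc_Iw_n<\|w_n\|_\infty/n,\qquad I=(0,\ell).
\end{equation}
By \eqref{E:uniform}, we may assume that $w_n\to w$ boundedly and locally uniformly. The limit equals a constant $w_*$ on $I$. Then $Z_n'\to F:=1+\E w$ in $\P$, and Lemma~\ref{L:speed}(a) gives $|F|^{-2}\leq1-2\Po w$. Since $w$ is constant on $I$, the function $F$ extends holomorphically across $I$ and is real there. In particular $1-2w_*\geq|F|^{-2}>0$ on $I$.

By \eqref{E:uniform}, the harmonic functions $C+\log|Z_n'|$ are nonnegative for a suitable $C$. They converge to $C+\log|F|$. For large $n$ they are continuous up to $I$, by \eqref{D:c}, and their Herglotz measures on $I$ are $(C-\frac12\log(1-2w_n))\,dx$. Passing to the limit in the measures, we find that $|F|^{-2}=1-2w_*$ on $I$. Being real with constant modulus, $F$ is constant on $I$, and hence in $\P$. Since $F\to1$ as $y\to-\infty$, we get $F\equiv1$. Therefore $w$ is constant and $w_*=0$; that is, $w\equiv0$.

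It follows that $\Po(w_n^2)(-i)\to0$, and \eqref{E:spread} gives $\|w_n\|_\infty\to0$. By Proposition~\ref{P:small}, $w_n=W_{A_n}$ for large $n$, where $A_n\to0$. Moreover $A_n\neq0$ by \eqref{E:contra}. Along a subsequence, $w_n/|A_n|$ converges boundedly and locally uniformly to $\cos(x+\theta)$ for some $\theta$. By \eqref{E:contra}, this limit is constant on $I$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stokes}]
Take $\epsilon_0=\epsilon_1/C_1$, where $C_1$ is the constant in \eqref{E:main} for $\ell=1$. Then $\mu\|w\|_\infty\leq\epsilon_1$, and Proposition~\ref{P:small} applies after scaling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:physical}]
Let $Z$ be as in Lemma~\ref{L:physical}. If $g<0$, then $w\equiv0$ by Theorem~\ref{T:main}. If $g>0$, we scale so that $\mu=1$. By \eqref{E:uniform} and \eqref{E:holder}, $|Z'|\leq C|y|^{-1/2}$ for $|y|\leq1$, whence $|Z(s)-Z(t)|\leq C|s-t|^{1/2}$ for real $s,t$ with $|s-t|\leq1$. The given arcs are therefore images of intervals whose lengths are bounded below, and \eqref{E:main} gives $w\equiv0$. In either case $Z'\equiv1$ and $\psi=cY$.
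\end{proof}

\end{document}
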